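\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cT{{\mathcal T}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\pa{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Global smoothing effect for the Landau equation\\
with large planar data and very hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}

We study the nonlinear, spatially inhomogeneous Landau equation with three velocity variables and one periodic space variable. For very hard potentials $1<\gamma\leq2$, every continuous, positive and rapidly decaying datum, of any size, generates a global solution which is $C^\infty$ for $t>0$. This range contains all the exponents for which Bedrossian, Chen, Gualdani, Ji, Vicol and Yang constructed singularities in three space variables. For $-3<\gamma\leq1$, we prove that a bound on one unweighted norm $L^p_{x,v}$, $p>4/(3+\gamma)$, implies a weighted $L^\infty$ bound. For Maxwellian molecules, the solution therefore stays smooth as long as it is bounded in $L^p$ for some $p>4/3$.

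\bigbreak\noindent Key words: Landau equation, large data, global regularity, smoothing effect, interaction functional.

\bigbreak\noindent AMS Classification: 35Q20, 35B65, 35B45, 35H10, 82C40

\section{Introduction}\label{s1}

The Kolmogorov equation $\pa_tu+v\cdot\nabla_xu=\Delta_vu$ diffuses only in $v$, and yet its solutions become smooth in all variables. Morimoto and Xu \cite{MX} obtained ultra-analytic or analytic forms of this effect for the homogeneous Landau equation with Maxwellian molecules and for two linear inhomogeneous models. For the nonlinear inhomogeneous equation, a more basic question comes first. Its coefficients are velocity integrals of the solution, and the conservation laws do not bound them at a given point $x$. Does a large solution stay smooth at all?

We consider this question for plane waves, that is, for the Cauchy problem
\begin{equation}\label{landau}
\left\{\begin{array}{l}
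\cT f:=\pa_tf+v_1\pa_xf=Q(f,f),\qquad x\in\TT=\RR/\ZZ,\ \ v\in\RR^3,\ \ t>0,\\
f|_{t=0}=f_0 .
\end{array}\right.
\end{equation}
No symmetry in $v$ is assumed. The collision operator is
$$
Q(h,f)=\nabla_v\cdot\big(\bar a(h)\nabla_vf-\bar b(h)f\big)
=\bar a(h):\nabla_v^2f+\bar c(h)f,
$$
where, with convolution in the velocity variable and $-3<\gamma\leq2$,
$$
\bar a(h)=\big(|z|^\gamma(|z|^2I-z\otimes z)\big)\star h,\quad
\bar b(h)=-2(|z|^\gamma z)\star h,\quad
\bar c(h)=2(\gamma+3)|z|^\gamma\star h .
$$
We write $\jp v=(1+|v|^2)^{1/2}$ and $\|g\|_k=\sup_{x,v}\jp v^k|g|$.

\begin{defi}\label{def1}
A function $g$ is rapidly decaying if $\|g\|_k<\infty$ for all $k$. A smooth solution on a time interval $I$ is a positive $C^\infty$ solution of $\cT f=Q(f,f)$ which is rapidly decaying with all its derivatives, locally uniformly in $t\in I$. A solution of (\ref{landau}) on $[0,T[$ is a smooth solution on $]0,T[$ which is continuous up to $t=0$, equals $f_0$ there, and is rapidly decaying uniformly near $t=0$.
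\end{defi}

Our main result requires no smallness, no closeness to a Maxwellian, and no hypothesis on the solution.

\begin{theo}\label{theo1}
Let $1<\gamma\leq2$, and let $f_0$ be continuous, positive and rapidly decaying on $\TT\times\RR^3$. Then the Cauchy problem (\ref{landau}) has a solution on $[0,+\infty[$. In particular
$$
f(t,\cdot,\cdot)\in{\mathcal S}(\TT\times\RR^3)\qquad\mbox{for all }t>0 .
$$
If $f_0\in{\mathcal S}(\TT\times\RR^3)$, the solution is unique.
\end{theo}

For $x\in\RR^3$ and $\sqrt3<\gamma\leq2$, Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} constructed smooth positive data, with Gaussian decay in $v$, whose solutions become singular in finite time. The mass and energy densities blow up, while $f$ stays bounded. Theorem \ref{theo1} shows that, for the same collision operators, neither this singularity nor any other can form in a periodic plane wave.

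Theorem \ref{theo1} rests on the following a priori estimate, which also covers Maxwellian molecules and soft potentials.

\begin{theo}\label{theo2}
Let $-3<\gamma\leq2$ and $T<+\infty$, and let $f$ be a smooth solution on $[0,T[$. If $\gamma\leq1$, assume in addition that
\begin{equation}\label{Lp}
\sup_{0\leq t<T}\|f(t)\|_{L^p(\TT\times\RR^3)}<+\infty
\qquad\mbox{for some }\ \frac4{3+\gamma}<p<+\infty .
\end{equation}
Then
\begin{equation}\label{main}
\sup_{0\leq t<T}\|f(t)\|_8\leq C .
\end{equation}
The constant depends only on $\gamma$, $T$, $\|f(0)\|_8$ and, when $\gamma\leq1$, on $p$ and the bound (\ref{Lp}).
\end{theo}

\begin{rema}
On the line, the equation is invariant under $f\mapsto\lambda^{3+\gamma}f(t,\lambda x,\lambda v)$. This map preserves the $L^p$ norm exactly when $p=4/(3+\gamma)$, and this exponent is less than $1$ exactly when $\gamma>1$. The mass then controls small velocity scales but not large ones, which is where the singularities of \cite{BCGJVY} develop. For large scales we use the energy.
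\end{rema}

For Maxwellian molecules and ordinary hard potentials we do not reach an unconditional theorem. We obtain the following criterion.

\begin{theo}\label{theo3}
Let $0\leq\gamma\leq1$ and let $f_0$ be as in Theorem \ref{theo1}. Then (\ref{landau}) has a solution on some interval $[0,T_*[$, unique if $f_0\in{\mathcal S}$, such that either $T_*=+\infty$ or
$$
\limsup_{t\to T_*}\|f(t)\|_{L^p(\TT\times\RR^3)}=+\infty
\qquad\mbox{for every }p>\frac4{3+\gamma}.
$$
\end{theo}

The proof of Theorem \ref{theo2} uses no upper or lower bound on $\bar a(f)$. We regard $\nabla_v\cdot(\bar a(f)\nabla_v)$ as a superposition of diffusions on spheres centred at the velocity of the collision partner. In Section \ref{s2}, a Poincar\'e inequality on these spheres shows that a weighted Lebesgue norm can grow only through pairs of particles of comparable speed, each pair being counted with the smaller of its two weights. In Section \ref{s3}, we control such pairs by a two-particle functional which is nonlinear in the values of $f$. This functional involves only the particles for which $\jp v^8f$ is large. They have little mass, so the effect of collisions on the functional is absorbed by the dissipation. All constants are polynomial in the Lebesgue exponent, and an iteration of Moser's type \cite{Moser} gives (\ref{main}). Section \ref{s4} treats existence, uniqueness and smoothing.

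Global smooth solutions of the inhomogeneous Landau equation are known near a Maxwellian \cite{Guo}, where they are analytic for $0\leq\gamma\leq1$ \cite{MX2,CLX}, and near vacuum \cite{Luk}. For large data they are known in the homogeneous case \cite{DV,GS}, for some homoenergetic flows \cite{CGN}, and for the Landau--Fermi--Dirac equation \cite{GH}, where $f$ is bounded by the exclusion principle. Otherwise one has renormalized solutions with defect measure \cite{Vil}, local solutions \cite{HST,ST}, and conditional regularity \cite{GIMV,CSS,HS,Sn,GHS}. The conditions in these last works are bounds which hold uniformly in $x$. We know of no published global regularity theorem for general large inhomogeneous data, even in one space variable.

Interaction functionals were brought into one-dimensional kinetic theory by Bony \cite{Bony}. They were applied to the Boltzmann equation with cutoff in \cite{Cer,BCP,Wyn}. The closest work to ours is that of Zhu \cite{Zhu}, who proves unconditional pointwise bounds for the hard sphere Boltzmann equation in one space variable, by combining the entropy with an interaction identity for the part of $f$ above a barrier. The collision integral there splits into gain and loss terms, which is not the case for the Landau operator. The favourable sign of collisions with slow partners, used in Section \ref{s2}, is familiar from \cite{DV,GHS}. Section \ref{s4} follows the scheme of \cite{CSS,HS,HST}; we include it because those papers do not cover our range of $\gamma$.

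\section{Weighted estimates for the Landau operator}\label{s2}

In this section and the next, $f$ is as in Theorem \ref{theo2}, and $L=\|f(0)\|_8$. We write $\bar a=\bar a(f)$ and so on, $z=v-v_*$, and $g_*=g(t,x,v_*)$. For $q\geq1$, set $n=8q+3$ and
$$
\ell=\jp v^8f,\qquad \Lambda=\jp v^3\ell^q,\qquad
H=f\Lambda=\jp v^nf^{q+1},\qquad E_q(t)=\iint H\,dv\,dx .
$$
The notation $A\lesssim B$ means $A\leq Cq^CB$, with $C$ depending only on $\gamma$, $p$ and $L$.

Put $\varrho=\min(|z|,\jp v)$ and $\kappa=|z|^2/\varrho^2\geq1$. The dissipation is $D=J+W$, where
$$
J=\iint\jp v^nf^{q-1}\,\bar a\nabla_vf\cdot\nabla_vf\,dv\,dx,\qquad
W=\iiint Hf_*|z|^\gamma\kappa\,dv_*\,dv\,dx .
$$
Let $\nabla_S$ be the gradient in $v$ tangential to the sphere of centre $v_*$ and radius $|z|$. Then
\begin{equation}\label{tang}
\bar a\nabla_vu\cdot\nabla_vu=\int f_*|z|^{\gamma+2}|\nabla_Su|^2\,dv_* .
\end{equation}
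Directly from the definitions,
\begin{equation}\label{basic}
\iint H\Big(\bar c+\frac{{\rm tr}\,\bar a}{\jp v^2}\Big)\lesssim W,\qquad
\iint\bar a\nabla_v\sqrt H\cdot\nabla_v\sqrt H\lesssim D .
\end{equation}

We need three inequalities on a sphere.

\begin{lemm}\label{lemS}
Let $S$ be a sphere of centre $v_*$ and radius $R$, let $u\in C^1(S)$ and $0<\delta\leq1/10$. For $v\in S$, let ${\rm Av}$ denote the mean over
$$
\{v'\in S:\ \delta\varrho/2\leq|v'-v|\leq\delta\varrho\},\qquad\varrho=\min(R,\jp v).
$$
Then, with an absolute constant $C$,
\begin{align}
\int_S\varrho^{-2}\,{\rm Av}\,|u(v)-u(v')|^2&\leq C\delta^2\int_S|\nabla_Su|^2,\label{S1}\\
\int_Su^2&\leq C\delta^{-2}\int_S\frac{z_1^2}{R^2}\,u^2+C\delta^2R^2\int_S|\nabla_Su|^2 .\label{S2}
\end{align}
Moreover, for $0<s\leq1$, $K\geq1$ and any $v'\in\RR^3$,
\begin{equation}\label{S3}
\int_{S\cap\{\jp v\leq2K\jp{v'}\}}\frac{|v-v'|^{2s-2}}{\jp{v'}^{2s}}\,u^2
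\leq C_sK^2\int_S\big(|\nabla_Su|^2+\varrho^{-2}u^2\big).
\end{equation}
\end{lemm}

\noindent{\bf Proof :} For dyadic $r$, cover the set $\{r\leq\varrho<2r\}$ by caps of chordal radius $2\delta r$ centred in it, whose doubles $\Gamma$ have bounded overlap. By the Poincar\'e inequality, one cap contributes to the left side of (\ref{S1}) at most
$$
C\delta^{-2}r^{-4}\int_\Gamma\!\int_\Gamma|u(v)-u(v')|^2\leq C\delta^2\int_\Gamma|\nabla_Su|^2 .
$$
Since $\varrho$ is $1$-Lipschitz, $\Gamma\subset\{r/2\leq\varrho\leq3r\}$. Summation gives (\ref{S1}).

For (\ref{S2}), only the band $|z_1|\leq\delta R$ has to be considered. We compare it with the band $\delta R\leq z_1\leq2\delta R$ by integrating $\nabla_Su$ along meridians.

For (\ref{S3}), put $r=2/s$. The Gagliardo--Nirenberg inequality on $S$ reads
$$
\|g\|_{L^{2r}}\leq C_s\|g\|_{L^2}^{1/r}\,[g]^{1-1/r},\qquad
[g]^2=\int_S\big(|\nabla_Sg|^2+R^{-2}g^2\big).
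$$
With H\"older's inequality for $\|g\|_{L^2}$, it gives $\|g^2\|_{L^r}\leq C_s|{\rm supp}\,g|^{1/r}[g]^2$. Let $V=\jp{v'}$. Take $g=\zeta u$, where $\zeta=1$ for $\jp v\leq2KV$, $\zeta=0$ for $\jp v\geq4KV$, and $|\nabla\zeta|\leq C/\jp v$. The part of $S$ inside a ball of radius $d$ has area at most $Cd^2$. The conjugate exponent $r'$ satisfies $(2-2s)r'<2$. So H\"older's inequality bounds the left side of (\ref{S3}) by
$$
C_sV^{-2s}(KV)^{2s-2+2/r'}(KV)^{2/r}[g]^2=C_sK^{2s}[g]^2 .
$$
This proves the lemma.

\bigbreak
The next proposition identifies the collisions which can increase $E_q$.

\begin{prop}\label{prop2}
There is a constant $K_0$ such that, with $K=K_0q$,
\begin{equation}\label{EX}
\frac{dE_q}{dt}+\frac14D\lesssim X:=
\iiint_{1/K\leq\jp{v_*}/\jp v\leq K}ff_*\min(\Lambda,\Lambda_*)\,|z|^\gamma\,dv_*\,dv\,dx .
\end{equation}
\end{prop}

\noindent{\bf Proof :} We multiply the equation by $(q+1)\jp v^nf^q$ and integrate by parts. This gives
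\begin{align*}
\frac{dE_q}{dt}+q(q+1)J
&=\iint f^{q+1}\big(q\bar c\jp v^n+2\bar b\cdot\nabla\jp v^n+\bar a:\nabla^2\jp v^n\big)\\
&=\iiint Hf_*|z|^\gamma\,m ,
\end{align*}
where
$$
m=2q(\gamma+3)-2n+2n\frac{\jp{v_*}^2}{\jp v^2}+n(n-2)\frac{|v\times v_*|^2}{\jp v^4}.
$$
We always have $|m|\leq Cq^2\kappa$. Write $W=W_1+\dots+W_4$ according to the partition
\begin{align*}
P_1&=\{\jp{v_*}<\jp v/K\},&
P_2&=\{\jp{v_*}\geq\jp v/K,\ \ell_*\leq\ell\},\\
P_3&=\{\jp v/K\leq\jp{v_*}\leq K\jp v,\ \ell_*>\ell\},&
P_4&=\{\jp{v_*}>K\jp v,\ \ell_*>\ell\}.
\end{align*}

Let $K_0\geq12$. On $P_1$ we have $\kappa\leq4$ and $m\leq10q-2n+n^2/K^2\leq-q\kappa$. Hence
$$
\frac{dE_q}{dt}+J+qW_1+W_2+W_3+W_4\leq C_0q^2(W_2+W_3+W_4),
$$
with $C_0$ independent of $K_0$. On $P_4$ we have $\kappa\leq4\jp{v_*}^2/\jp v^2$ and $\Lambda\leq\Lambda_*\jp v^3/\jp{v_*}^3$, so $\Lambda\kappa\leq4\Lambda_*/K$. The exchange of $v$ and $v_*$ maps $P_4$ into $P_1$, and therefore $W_4\leq4W_1/K$. We fix $K_0\geq8C_0$ and obtain
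\begin{equation}\label{E23}
\frac{dE_q}{dt}+\frac12D\leq C_0q^2(W_2+W_3).
\end{equation}
On $P_3$ we have $\kappa\leq4K^2$ and $\Lambda\leq K^3\Lambda_*$, so $W_3\lesssim X$.

It remains to estimate $W_2$. Let $u=\sqrt H$. For any $v'$,
$$
u(v)^2\leq4|u(v)-u(v')|^2+H(v)\,{\bf 1}_{\{H(v')\geq H(v)/4\}} .
$$
We apply ${\rm Av}$ on the sphere of centre $v_*$ through $v$. By (\ref{S1}), (\ref{tang}) and (\ref{basic}), the contribution of the first term to $W_2$ is $\lesssim\delta^2D$. For the second term, note that on $P_2$
$$
2K\jp{v_*}\geq\max(\jp v,|z|)=\jp v\sqrt\kappa,\qquad\mbox{so that}\qquad
f_*\leq f\,\frac{\jp v^8}{\jp{v_*}^8}\lesssim f\kappa^{-4}.
$$
Thus
\begin{equation}\label{W2}
W_2\lesssim\delta^2D+\iint H(v)f(v)\,\nu_v\big(\{v':H(v')\geq H(v)/4\}\big)\,dv\,dx,
\end{equation}
where the measure $\nu_v$ is defined by
$$
\int\varphi\,d\nu_v=\int_{\RR^3}|z|^\gamma\kappa^{-3}\,{\rm Av}\,\varphi\ dv_* .
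$$

The measure $\nu_v$ is invariant under rotations about $v$, and it is supported in $|v'-v|\leq\delta\jp v$. A cap of chordal radius $d$ has area $\pi d^2$. So, for fixed $v_*$, the variable $d=|v'-v|$ has under ${\rm Av}$ a density at most $C/d$, supported in $[\delta\varrho/2,\delta\varrho]$. With $R=|z|$, the density of $\nu_v$ in $\RR^3$ at distance $d$ from $v$ is therefore at most
$$
Cd^{-3}\int_0^\infty{\bf 1}_{\{d/\delta\leq\varrho\leq2d/\delta\}}R^{\gamma+2}\kappa^{-3}\,dR
\leq Cd^{-3}(d/\delta)^{\gamma+3}\leq C\delta^{-5}d^\gamma .
$$
Here the range $R\geq\jp v$, on which $\kappa^{-3}=(\jp v/R)^6$, contributes $C\jp v^{\gamma+3}$ to the integral, and only when $\jp v\leq2d/\delta$.

Finally, suppose that $|v'-v|\leq\jp v/10$ and $H(v')\geq H(v)/4$. We have
$$
f=H^{\frac1{q+1}}\jp v^{-\frac n{q+1}},\qquad
\Lambda=H^{\frac q{q+1}}\jp v^{\frac n{q+1}},\qquad\frac n{q+1}\leq8 .
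$$
It follows that $f(v')\geq f(v)/5$ and $\Lambda(v')\geq\Lambda(v)/10$, and so
$$
H(v)f(v)\leq50f(v)f(v')\min(\Lambda(v),\Lambda(v')).
$$
Now (\ref{W2}) gives $W_2\lesssim\delta^2D+\delta^{-5}X$. We insert this in (\ref{E23}) and take $1/\delta=Cq^C$ with $C$ large. This proves Proposition \ref{prop2}.

\section{A priori bounds for planar Landau equations}\label{s3}

We now prove Theorem \ref{theo2}. For $0<s\leq1$, put
$$
\theta=\frac{1+s-\gamma}{3+\gamma}.
$$
If $\gamma>1$, we take $s=\gamma-1$, so that $\theta=0$. If $\gamma\leq1$, we take $s>0$ so small that
\begin{equation}\label{choice}
\frac\theta{p-1}+\frac s2<1 .
\end{equation}
This is possible because $p-1>(1-\gamma)/(3+\gamma)$. From now on $q\geq q_0=\max(1,2\theta)$. Set
$$
N(\lambda)=\sup_{t<T}\iint_{\ell\geq\lambda}f(1+f)^\theta\jp v^s\,dv\,dx,\qquad
N_2(\lambda)=\sup_{t<T}\iint_{\ell\geq\lambda}f\jp v^2\,dv\,dx .
$$

\begin{lemm}\label{lemN}
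We have $N_2(\lambda)\leq CL$. Moreover $N(\lambda)\to0$ as $\lambda\to\infty$, at a rate which depends only on the quantities listed in Theorem \ref{theo2}.
\end{lemm}

\noindent{\bf Proof :} The conservation of mass and energy and the $H$-theorem bound $\iint f(\jp v^2+\log_+f)$ in terms of $L$. If $\ell\geq\lambda\geq2$, then $\jp v\geq\lambda^{1/16}$ or $f\geq\lambda^{1/2}$. Hence $\iint_{\ell\geq\lambda}f\leq C/\log\lambda$. We conclude by H\"older's inequality for the measure $f\,dv\,dx$. It uses $s<2$ when $\gamma>1$, and (\ref{Lp}), (\ref{choice}) when $\gamma\leq1$.

\bigbreak
We next define the interaction functional. Let $\lambda\geq2$, $\lambda_q=2^{-1/q}\lambda$ and $0<\varepsilon\leq1$. Let $0\leq\eta\leq1$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty[$. We regard $\ell,\Lambda,H$ as functions of the independent variables $(f,v)$, and $\ell',\Lambda',H'$ as the same functions of $(f',v')$. With $z=v-v'$, put
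\begin{align*}
\Theta&=\frac{\Lambda\Lambda'}{\Lambda+\Lambda'}
\left[\eta\Big(\frac{K\jp v}{\jp{v'}}\Big)\eta\Big(\frac{K\jp{v'}}{\jp v}\Big)
\eta\Big(\frac{\ell^q}{\lambda^q}\Big)\eta\Big(\frac{\ell'^q}{\lambda^q}\Big)\right]^2,\\
\psi&=|z|^{s-1}\big(|z|^2+\mu^2\big)^{(\gamma-1-s)/2},\qquad
\mu=\varepsilon(1+f+f')^{-1/(3+\gamma)},\\
\cK&=ff'\,\Theta\,\psi\,z_1 .
\end{align*}
The kernel $\cK$ is antisymmetric in the two particles. We have $\psi\leq|z|^{\gamma-2}$, and $\psi\geq|z|^{\gamma-2}/C$ for $|z|\geq\mu$. When $\gamma>1$, simply $\psi=|z|^{\gamma-2}$.

Let $\beta$ be the periodic function equal to $\frac12-x$ on $]0,1[$. Its derivative is the Dirac mass at $0$ minus $1$. Evaluating $\cK$ at $f=f(t,x,v)$ and $f'=f(t,x',v')$, we set
\begin{gather*}
B=\int\beta(x-x')\,\cK\,dv\,dv'\,dx\,dx',\\
Y=\int z_1\cK\big|_{x'=x}\,dv\,dv'\,dx,\qquad
Z=\int z_1\cK\,dv\,dv'\,dx\,dx' .
\end{gather*}
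We show first that $Y$ controls $X$.

\begin{prop}\label{prop3}
For $0<\delta\leq1/10$, with constants independent of $\delta,\varepsilon,\lambda$,
\begin{equation}\label{XY}
X\lesssim\lambda^{q+1}+\varepsilon^{3+\gamma}E_q+\delta^2D+\delta^{-2}Y .
\end{equation}
\end{prop}

\noindent{\bf Proof :} Here $(f',v')=(f_*,v_*)$. The integrand of $X$ is symmetric, and we split the domain into three parts.

If $\min(\ell,\ell_*)\leq\lambda$, we may assume $\ell\leq\lambda$. Then $H\leq\lambda^{q+1}\jp v^{-5}$. After integration in $v$, this part is $\lesssim\lambda^{q+1}\iint f_*\jp{v_*}^{\gamma-2}\lesssim\lambda^{q+1}$.

If $|z|\leq\mu$, we may assume $f_*\leq f$. This part is at most
$$
2\iint Hf\int_{|z|^{3+\gamma}\leq\varepsilon^{3+\gamma}/(1+f)}|z|^\gamma\,dz\,dv\,dx
\leq C\varepsilon^{3+\gamma}E_q .
$$

On the rest, all the cutoffs in $\Theta$ equal $1$. So the integrand is at most $Cf_*w^2$, where $w^2=f\Theta\psi|z|^2$. On each sphere of centre $v_*$, the function $v\mapsto w$ is $C^1$. Since $f\pa_f\log\psi$ is bounded independently of $\varepsilon$,
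$$
|\nabla_Sw|^2\lesssim|z|^\gamma\big(\jp v^nf^{q-1}|\nabla_Sf|^2+\jp v^{-2}H\big).
$$
We apply (\ref{S2}) to $w$, multiply by $f_*$, and integrate in $R$, $v_*$ and $x$. This gives $\iiint f_*w^2\lesssim\delta^{-2}Y+\delta^2D$, and (\ref{XY}) is proved.

\bigbreak
We now fix $1/\delta$ and $1/\varepsilon$ of the form $Cq^C$, so large that (\ref{EX}) and (\ref{XY}) imply
\begin{equation}\label{EY}
\frac{dE_q}{dt}+\frac18D\leq E_q+b\lambda^{q+1}+bY,\qquad b=Cq^C .
\end{equation}
Negative powers of $\varepsilon$ are from now on included in the sign $\lesssim$.

\begin{prop}\label{prop4}
We have $dB/dt=Y-Z+{\mathcal R}$, where
$$
|B|\lesssim N(\lambda_q)E_q,\qquad
0\leq Z\lesssim\big(N(\lambda_q)+N_2(\lambda_q)\big)E_q,\qquad
|{\mathcal R}|\lesssim N(\lambda_q)D .
$$
\end{prop}

\noindent{\bf Proof :} The integrand of $B$ has compact support in $(v,v')$, locally uniformly in $t$, so we may differentiate it. The transport terms give
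$$
-\int\beta(x-x')(v_1\pa_x+v_1'\pa_{x'})\cK=\int(\pa_x\beta)(x-x')\,z_1\cK=Y-Z .
$$
The two collision terms are equal, because $\beta$ is odd and $\cK$ is antisymmetric. Thus
$$
{\mathcal R}=2\int\beta(x-x')\,\pa_f\cK\ Q(f,f)(t,x,v)\,dv\,dv'\,dx\,dx' .
$$

On the support of $\Theta$ we have $\ell'\geq\lambda_q$, $\jp v\lesssim\jp{v'}\lesssim\jp v$ and $|z|\lesssim\jp v$. We also have there
\begin{equation}\label{minL}
\min(\Lambda,\Lambda')(1+f+f')^\theta\lesssim\Lambda(1+f')^\theta .
\end{equation}
Indeed, if $\ell\leq\ell'$, then $f\lesssim f'$. If $\ell>\ell'$, then $\Lambda'\lesssim\Lambda(\ell'/\ell)^q$ and $1+f+f'\lesssim(\ell/\ell')(1+f')$, and we use $q\geq\theta$.

Next, $\psi\leq|z|^{s-1}\mu^{\gamma-1-s}\lesssim|z|^{s-1}(1+f+f')^\theta$. In the resulting bound for $\cK$, each derivative $f\pa_f$ costs a factor $\lesssim1$. The gradient $\nabla_v$ at fixed $f$ costs a factor $\lesssim\jp v^{-1}+|z|^{-1}\lesssim|z|^{-1}$. By (\ref{minL}), we obtain for $j=0,1,2$
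\begin{equation}\label{symb}
|f^j\pa_f^j\cK|\lesssim\omega'H,\qquad|f^j\pa_f^j\nabla_v\cK|\lesssim\omega'H\phi,
\end{equation}
where
$$
\omega'=f'(1+f')^\theta\jp{v'}^s\,{\bf 1}_{\{\ell'\geq\lambda_q\}},\qquad
\phi=\frac{|v-v'|^{s-1}}{\jp{v'}^s}\,{\bf 1}_{\{\jp v\leq2K\jp{v'}\}} .
$$
Since $\iint\omega'\,dv'\,dx'\leq N(\lambda_q)$, the bound for $B$ follows.

For $Z$, we use $\psi z_1^2\leq(|z|^2+\mu^2)^{\gamma/2}$. If $\gamma\geq0$, this is $\lesssim\jp{v'}^2$. If $\gamma<0$, it is at most $\mu^\gamma\lesssim(1+f+f')^\theta$, and (\ref{minL}) applies.

For ${\mathcal R}$, fix $(x',v')$. The functions $v\mapsto\cK$ and $v\mapsto\pa_f\cK$ are compactly supported and belong to $W^{1,1}$. We may therefore integrate by parts:
\begin{align*}
\int\pa_f\cK\,Q(f,f)\,dv=\int\Big\{&-\pa_f^2\cK\ \bar a\nabla_vf\cdot\nabla_vf
-\bar a\nabla_vf\cdot\nabla_v\pa_f\cK\\
&+\bar b\cdot\nabla_v\cK+\bar c\,(f\pa_f\cK-\cK)\Big\}\,dv .
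\end{align*}
On the right, $\nabla_v$ acts on $\cK$ at fixed $f$. We use (\ref{symb}), the Cauchy--Schwarz inequality for the form $\bar a$, and $|\bar b|^2\leq C\bar c\,{\rm tr}\,\bar a$. This gives
$$
\int_\TT\Big|\int\pa_f\cK\,Q(f,f)\,dv\Big|\,dx
\lesssim\omega'\Big(D+\iint H\phi^2\,{\rm tr}\,\bar a\,dv\,dx\Big).
$$
The last integral equals $2\iiint f_*|z|^{\gamma+2}H\phi^2$, where now $z=v-v_*$. We apply (\ref{S3}) to $\sqrt H$ on each sphere of centre $v_*$. By (\ref{tang}) and (\ref{basic}),
$$
\iiint f_*|z|^{\gamma+2}H\phi^2\lesssim
\iiint f_*|z|^{\gamma+2}\big(|\nabla_S\sqrt H|^2+\varrho^{-2}H\big)\lesssim D,
$$
uniformly in $v'$. Integration in $(x',v')$ completes the proof of Proposition \ref{prop4}.

\bigskip
\noindent{\bf End of proof of Theorem \ref{theo2} :}

Write $N,N_2$ for their values at $\lambda_q$. By (\ref{EY}) and Proposition \ref{prop4}, there is $b_1=Cq^C$, independent of $\lambda$, such that $|bB|\leq b_1NE_q$ and
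$$
\frac d{dt}(E_q-bB)+\Big(\frac18-b_1N\Big)D\leq\big(1+b_1N+b_1N_2\big)E_q+b\lambda^{q+1}.
$$
Suppose that
\begin{equation}\label{small}
b_1N(\lambda_q)\leq1/8 .
\end{equation}
Then $E_q/2\leq E_q-bB\leq2E_q$, and Gronwall's lemma gives
\begin{equation}\label{gron}
\sup_{t<T}E_q(t)\leq2e^{(4+2b_1N_2)T}\big(2E_q(0)+bT\lambda^{q+1}\big).
\end{equation}
Since $H=\ell^{q+1}\jp v^{-5}$, we have $E_q(0)\leq CL^{q+1}$. Put
$$
M_q=\max\Big(2,\ L,\ \sup_{t<T}E_q(t)^{1/q}\Big).
$$
For $q=q_0$, Lemma \ref{lemN} provides a $\lambda$ satisfying (\ref{small}). So $M_{q_0}$ is bounded in terms of the quantities listed in the theorem.

Now let $q=2r$ with $r\geq q_0$, and suppose $M_r<\infty$. Where $\ell\geq\lambda_q\geq1$, we have $1+f\leq2\ell$. Also $\lambda_q^{\theta-r}\leq2\lambda^{\theta-r}$. Hence
$$
N(\lambda_q)+N_2(\lambda_q)\leq2^{\theta+2}\lambda^{\theta-r}M_r^r .
$$
We choose $\lambda=(2^{\theta+5}b_1M_r^r)^{1/(r-\theta)}\geq M_r$. Then $b_1(N+N_2)\leq1/8$, and (\ref{gron}) gives $M_q^q\leq C_Tq^C\lambda^{q+1}$. Since $r\geq2\theta$, it follows that
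$$
\log M_{2r}\leq\Big(1+\frac Cr\Big)\log M_r+C_T\frac{\log(2r)}r .
$$
Along $r=2^jq_0$, the series $\sum1/r$ and $\sum\log(2r)/r$ converge. So the sequence $M_{2^jq_0}$ is bounded. As $\sup_{x,v}\ell(t)\leq\liminf_jM_{2^jq_0}$ for every $t<T$, Theorem \ref{theo2} is proved.

\section{The Cauchy problem for planar Landau equations}\label{s4}

In this section $0\leq\gamma\leq2$, and we prove Theorems \ref{theo1} and \ref{theo3}. We call a continuous function $h(t,x,v)$ admissible, with constants $m,L>0$, if
$$
m\,{\bf 1}_{\{|v|\leq1/2\}}\leq h\leq L\jp v^{-8}.
$$
We have $\bar a(h)e\cdot e=\int h_*|z|^\gamma|z\times e|^2dv_*$. For admissible $h$ this gives
\begin{equation}\label{ell}
C^{-1}a_0(v)\leq\bar a(h)\leq Ca_0(v),\qquad a_0(v)=\jp v^\gamma\big(\jp v^2I-v\otimes v\big).
\end{equation}
Moreover $|\bar b(h)|\leq C\jp v^3$ and $\bar c(h)\leq C\jp v^2$. The upper bounds depend only on $L$.

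We use three barriers. First, for $k\geq8$,
\begin{equation}\label{B1}
Q(h,\jp v^{-k})\leq C_{k,m,L}\jp v^{-k}.
\end{equation}
Indeed,
$$
\jp v^{k-\gamma}Q(h,\jp v^{-k})=\int h_*\frac{|z|^\gamma}{\jp v^\gamma}
\Big(2\gamma+6-2k\frac{|z|^2}{\jp v^2}+k(k+2)\frac{|v\times v_*|^2}{\jp v^4}\Big)dv_* .
$$
The integrand is bounded by $C_kL\jp{v_*}^{-4}$. So the integral equals $(2\gamma+6-2k)\int h_*+o(1)$ as $|v|\to\infty$, uniformly in $h$, and it is negative for large $|v|$. By the maximum principle, a rapidly decaying classical solution of $\cT g=Q(h,g)+S$ then satisfies
\begin{equation}\label{MP}
\|g(t)\|_k\leq e^{Ct}\Big(\|g(0)\|_k+\int_0^t\|S(t')\|_k\,dt'\Big),\qquad C=C_{k,m,L}.
\end{equation}

Second, let $\varphi_R=(R^2-|v|^2)_+^3$. By (\ref{ell}), $\bar a(h):\nabla^2\varphi_R\geq0$ near $|v|=R$. Hence
\begin{equation}\label{B2}
Q(h,\varphi_R)\geq-C_{R,m,L}\,\varphi_R .
\end{equation}

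Third, suppose only that $0\leq h\leq L\jp v^{-8}$, and let $g\geq0$ solve $\cT g=Q(h,g)$. On $|v|\leq1$, the function $1-|v|^2-C_L(t-t_0)$ is a subsolution for $\cT-\bar a(h):\nabla_v^2$. With $\tau_L=1/(4C_L)$, we deduce
\begin{equation}\label{B3}
\min_{x,\,|v|\leq1/2}g(t)\geq\frac12\min_{x,\,|v|\leq1}g(t_0),\qquad t_0\leq t\leq t_0+\tau_L .
\end{equation}

We also use two known interior estimates for classical solutions. They are stated for $x,v\in\RR^3$, on the cylinders ${\mathcal Q}_r=\,]-r^2,0]\times B_{r^3}\times B_r$, and for a symmetric matrix $C_0^{-1}I\leq A\leq C_0I$. H\"older norms are the usual ones.

\smallskip
(a) (\cite{GIMV}) If $(\pa_t+v\cdot\nabla_x)g=\nabla_v\cdot(A\nabla_vg)+A_1\cdot\nabla_vg+S$ in ${\mathcal Q}_1$ and $|A_1|\leq C_0$, then $\|g\|_{C^\alpha({\mathcal Q}_{1/2})}\leq C(\|g\|_{L^\infty}+\|S\|_{L^\infty})$. Here $\alpha>0$ and $C$ depend only on $C_0$.

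\smallskip
(b) (\cite{HS,Loh}) If $(\pa_t+v\cdot\nabla_x)g=A:\nabla_v^2g+S$ in ${\mathcal Q}_1$ and $\|A\|_{C^\alpha}\leq C_0$, then, for some $\alpha'>0$, the $C^{\alpha'}$ norms of $g,\nabla_vg,\nabla_v^2g$ and the $C^{2/3}_x$ norm of $g$ on ${\mathcal Q}_{1/2}$ are at most $C(\|g\|_{L^\infty}+\|S\|_{C^\alpha})$. Here $\alpha'$ and $C$ depend only on $C_0$ and $\alpha$.

\smallskip
Let $\cH$ be the space of functions $g$ on $]0,\tau]\times\TT\times\RR^3$ such that, for some $\alpha>0$, $\jp v^kg\in C^\alpha([t_1,\tau]\times\TT\times\RR^3)$ for all $k$ and all $t_1>0$. Put $\Delta_yg=g(t,x+y,v)-g(t,x,v)$.

\begin{lemm}\label{lemR}
Let $h$ be admissible, and let $g$ be a classical solution of $\cT g=Q(h,g)+S$. Assume that $g$ and $S$ are rapidly decaying, locally uniformly in $t\in\,]0,\tau]$. Then $g\in\cH$. If also $h,S\in\cH$, then $\nabla_vg,\nabla_v^2g\in\cH$, and $|y|^{-3/5}\Delta_yg$ is bounded in $\cH$ for $0<|y|\leq1$. The bounds are uniform when the hypotheses are.
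\end{lemm}

\noindent{\bf Proof :} Regard $g$ as a function of $x\in\RR^3$. Given $(t_0,x_0,v_0)$, let $\Sigma=a_0(v_0)^{1/2}$, so that $I\leq\Sigma\leq\jp{v_0}^2I$. We use the change of variables
\begin{equation}\label{cv}
(t,x,v)=\big(t_0+r^2t',\ x_0+r^2t'v_0+r^3\Sigma x',\ v_0+r\Sigma v'\big),
\end{equation}
with $r=\frac12\min(1,\sqrt{t_0})\jp{v_0}^{-N_0}$ and $N_0\geq3$. It transforms $r^2\cT$ into $\pa_{t'}+v'\cdot\nabla_{x'}$. By (\ref{ell}), the new diffusion matrix $\Sigma^{-1}\bar a(h)\Sigma^{-1}$ is uniformly elliptic on ${\mathcal Q}_1$. The new lower order coefficients are bounded.

If $h\in\cH$, the coefficients are H\"older continuous, with local norms growing polynomially in $v$. For $N_0$ large, their H\"older norms in the new variables are then bounded uniformly in $v_0$. We apply (a), and then (b), placing $\bar c(h)g$ in the source. The return to the original variables costs powers of $t_0^{-1}$ and $\jp{v_0}$, and the latter are absorbed by the rapid decay. The last assertion follows by interpolation between $\|\Delta_yg\|_k\leq C_k|y|^{2/3}$ and the H\"older bound for $g$.

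\begin{prop}\label{prop5}
Let $f_0$ be continuous, positive and rapidly decaying, with $\|f_0\|_8\leq L$ and $f_0\geq m$ for $|v|\leq1$. Then (\ref{landau}) has a solution on $[0,\tau[$, where $\tau>0$ depends only on $\gamma,m,L$. If $f_0\in{\mathcal S}$, any two solutions agree on their common interval.
\end{prop}

\noindent{\bf Proof :} {\it Existence.} Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$. Choose smooth, nonnegative and compactly supported $f_{0,j}$ converging to $f_0$ in every norm $\|\cdot\|_k$. For $j$ large, put $f_j=f_{0,j}$ for $t\leq0$, and solve
$$
\cT f_j=\chi(v/3j)^2\,Q(h_j,f_j),\qquad h_j(t)=\chi(v/j)f_j(t-1/j),
$$
on successive time intervals of length $1/j$. On each of them this is a linear equation with smooth coefficients. As long as $h_j$ is admissible, the diffusion matrix has a smooth, compactly supported square root. The Feynman--Kac formula then gives a smooth nonnegative solution, compactly supported in $v$.

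The factor $\chi^2$ does not affect (\ref{MP}) or (\ref{B3}). By induction on the intervals, $h_j$ is therefore admissible with constants $m/4,\,4L$ up to a time $\tau=\tau(m,L)$. By (\ref{MP}), the $f_j$ are rapidly decaying on $[0,\tau]$, uniformly in $j$.

The first part of the proof of Lemma \ref{lemR} applies to $f_j$ for $|v|\leq2j$. It bounds $h_j$ in the norms of $\cH$, for $j$ large depending on $t_1$. The second part then bounds $\nabla_v^2f_j$ and $\cT f_j$ in H\"older norms on compact subsets of $\{t>0\}$. A subsequence converges to an admissible, rapidly decaying classical solution $f$.

For a smooth compactly supported $g_0(x,v)$, (\ref{MP}) gives
$$
\|f_j(t)-g_0\|_8\leq C\big(\|f_{0,j}-g_0\|_8+C_{g_0}t\big).
$$
So $f$ is continuous at $t=0$, with value $f_0$. It is positive by (\ref{B2}).

\smallskip
{\it Smoothness.} By Lemma \ref{lemR}, $f,\nabla_vf,\nabla_v^2f\in\cH$. Suppose that the same holds for $\pa_x^if$, $i\leq j$, and that $g=\pa_x^jf$ is a classical solution of
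$$
\cT g=Q(f,g)+S_j,\qquad S_j=\sum_{i=1}^j\binom ji Q(\pa_x^if,\pa_x^{j-i}f)\in\cH .
$$
By the lemma, $|y|^{-3/5}\Delta_yg$ is bounded in $\cH$. The function $\Delta_yg$ solves the same equation with source
\begin{equation}\label{src}
Q\big(\Delta_yf,g(\cdot+y)\big)+\Delta_yS_j .
\end{equation}
In $S_j$ the second argument of $Q$ carries at most $j-1$ derivatives. So (\ref{src}), divided by $|y|^{3/5}$, is bounded in $\cH$. A second application of the lemma gives $\|\Delta_y^2g\|_k\leq C_k|y|^{6/5}$. Hence $\pa_xg$ exists and is rapidly decaying.

We now divide $\Delta_yg$ and (\ref{src}) by $y$, apply the two parts of the lemma in turn, and let $y\to0$. This gives the induction hypothesis for $j+1$.

Derivatives in $v$ follow from difference quotients in $v$. Indeed, $Q$ commutes with translations, the commutator with $\cT$ is a derivative in $x$, and the lemma gains two derivatives in $v$. Derivatives in $t$ are then given by the equation.

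\smallskip
{\it Uniqueness.} Let $f_0\in{\mathcal S}$, and let $f,\tilde f$ be two solutions. On a compact time interval both are admissible. The function $g=f-f_0$ solves $\cT g=Q(f,g)+S$, with $S=Q(f,f_0)-v_1\pa_xf_0$. By (\ref{MP}), $\|g(t)\|_k\leq C_kt$.

Estimate (a) in the variables (\ref{cv}) bounds the local $C^\alpha$ seminorm of $g$ by $C_kt_0^{1-3\alpha/2}\jp{v_0}^{-k}$. We take $\alpha\leq2/3$, and use $\|g(t)\|_k\leq C_kt$ for larger increments. It follows that $\jp v^kf$ and $\jp v^kS$ are H\"older continuous up to $t=0$. Now (b) gives $r^2|\nabla_v^2g|\leq C_kt_0\jp{v_0}^{-k}$. Thus $\nabla_v^2f$ is rapidly decaying, uniformly up to $t=0$.

The difference $w=f-\tilde f$ solves $\cT w=Q(\tilde f,w)+Q(w,f)$, and $\|Q(w,f)\|_8\leq C\|w\|_8$. By (\ref{MP}) and Gronwall's lemma, $w=0$. Proposition \ref{prop5} is proved.

\bigskip
\noindent{\bf End of proof of Theorems \ref{theo1} and \ref{theo3} :}

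We take the solution given by Proposition \ref{prop5}. It belongs to ${\mathcal S}$ at positive times, so it has a unique maximal extension, defined on $[0,T_*[$. Suppose that $T_*<+\infty$. If $\gamma\leq1$, suppose also that $\|f(t)\|_{L^p}$ stays bounded for some $p>4/(3+\gamma)$; by interpolation with the mass we may take $p$ finite.

Theorem \ref{theo2}, applied from the time $T_*/2$, gives $\|f(t)\|_8\leq L$ on $[0,T_*[$ for some $L$. Choose $t_0\in\,]0,T_*[$ with $T_*-t_0\leq\tau_L$. Since $f(t_0)>0$, (\ref{B3}) shows that $f$ is admissible on $[t_0,T_*[$. By (\ref{B2}) with $R=2$, there is then $m>0$ such that $f\geq m$ for $|v|\leq1$ and $t_0\leq t<T_*$.

Proposition \ref{prop5} can now be applied from any time in $[t_0,T_*[$, with the same existence time $\tau(m,L)$. By uniqueness, this extends $f$ beyond $T_*$, which is a contradiction. Theorems \ref{theo1} and \ref{theo3} are proved.

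\begin{rema}
The hypothesis (\ref{Lp}) is used only in Lemma \ref{lemN}. Inequality (\ref{S3}) requires $s>0$, and for $\gamma\leq1$ this forces $\theta>0$. The entropy then no longer controls $N(\lambda)$. For Maxwellian molecules, global regularity of large plane waves is thus reduced to an a priori bound in $L^p$ for one $p>4/3$, which we have not proved.
\end{rema}

\end{document}
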